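\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calM}{\mathcal M}
\newcommand{\calR}{\mathcal R}
\newcommand{\calT}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\vare}{\varepsilon}
\newcommand{\vol}{{\rm vol}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ad}{{\rm Ad}}

\title[Kleinian groups inside the figure-eight knot group]{Convex cocompact Kleinian groups inside the figure-eight knot group and all other lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

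\begin{document}

\begin{abstract}
We prove an Ehrenpreis theorem in dimension three: every convex cocompact hyperbolic 3-manifold of infinite volume has a finite covering that is almost isometric to a covering of any prescribed finite-volume hyperbolic 3-manifold $M$. The manifold $M$ may have cusps, and a single finite covering works for all $M$ of bounded volume.

In particular, every convex cocompact Kleinian group of infinite covolume is virtually a subgroup of the figure-eight knot group and of every Bianchi group. Francaviglia, Frigerio, and Martelli asked whether every closed hyperbolic 3-manifold is virtually a long Dehn filling of a covering of the figure-eight knot complement. We prove a version of this statement for manifolds cut along a surface. The closed case remains open.
\end{abstract}

\maketitle

\section*{Introduction}
The Ehrenpreis conjecture, proved by Kahn and Markovic \cite{KM2}, says that any two closed hyperbolic surfaces have almost isometric finite coverings. Mostow rigidity forbids the same statement for closed 3-manifolds. In their study of stable complexity, Francaviglia, Frigerio, and Martelli proposed a substitute. Let $\mathcal H_l$ be the set of hyperbolic manifolds obtained by filling a finite covering of the figure-eight knot complement along slopes longer than $l$.

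\begin{quest}[\cite{FFM}]\label{ffm:quest}
Does every closed hyperbolic 3-manifold have, for every $l$, a finite covering in $\mathcal H_l$?
\end{quest}

Their aim was to compare stable complexity with simplicial volume; the analogous comparison for stable integral simplicial volume was later made by ergodic methods \cite{FLPS}. We study here the Ehrenpreis problem itself, and show that the obstruction coming from rigidity disappears as soon as one of the two manifolds has boundary. All manifolds are connected and orientable.

\begin{teo}\label{main:teo}
Let $N$ be a convex cocompact hyperbolic 3-manifold of infinite volume, and let $M$ be a finite-volume hyperbolic 3-manifold, closed or cusped. For every $\vare>0$, some finite covering of $N$ is $(1+\vare)$-bilipschitz homeomorphic to a covering of $M$.
\end{teo}

When $\pi_1(N)$ is free this is essentially due to Bowen \cite{Bow}. When $N$ is Fuchsian it is the surface subgroup theorem of Kahn and Markovic \cite{KM1} for closed $M$, and the theorem of Kahn and Wright \cite{KW} for cusped $M$; see also \cite{CF}. Sun \cite{Sun} used the methods of \cite{KM1} to immerse certain 2-complexes made of surfaces glued along curves. All these groups split over cyclic subgroups. Theorem \ref{main:teo} also applies to groups that do not, such as those of manifolds with geodesic boundary. For these, Brooks \cite{Bro} showed that a small deformation is contained in \emph{some} lattice; here the lattice is prescribed.

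\begin{cor}\label{groups:cor}
Let $Y$ be a compact irreducible 3-manifold with non-empty boundary such that $\pi_1(Y)$ does not contain $\Z^2$. Every lattice in ${\rm PSL}_2(\mathbb C)$ contains a copy of a finite-index subgroup of $\pi_1(Y)$. Hence all lattices have, up to abstract commensurability, the same finitely generated infinite-index subgroups not containing $\Z^2$.
\end{cor}

This applies for instance to ${\rm PSL}_2(\Z[i])$ and to the figure-eight knot group. The cusped case of Theorem \ref{main:teo} also gives a uniformity that is new for closed manifolds.

\begin{teo}\label{uniform:teo}
Given $N$, $\vare$, and $v>0$, there is one finite covering of $N$ that satisfies the conclusion of Theorem \ref{main:teo} for all $M$ of volume at most $v$.
\end{teo}

We obtain the following version of Question \ref{ffm:quest} for manifolds with boundary.

\begin{cor}\label{cut:cor}
Let $Y$ be a component of a closed hyperbolic 3-manifold cut along an embedded quasi-Fuchsian surface, and let $\vare>0$. Some finite covering of $Y$ has a $\pi_1$-injective, locally $(1+\vare)$-bilipschitz embedding in a finite covering of the figure-eight knot complement and, for every $l$, in a manifold of $\mathcal H_l$.
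\end{cor}

The proof uses neither pairs of pants nor mixing. From \cite{Bow} we take the idea of encoding finite coverings of a graph by linear equations, and a convexity argument. A correction procedure plays the role that good pants homology has in \cite{KM2}. The main algebraic input is a theorem of Jaikin-Zapirain on free groups \cite{Jai}.

\subsection{Structure of the paper}
Section \ref{prel:sec} collects known results. In Section \ref{split:sec} we split $\pi_1(N)$ along free groups and outline the proof. Section \ref{random:sec} shows that this splitting is flexible, and Section \ref{weights:sec} uses the flexibility to correct approximate solutions of the gluing equations. In Section \ref{cusps:sec} we construct such solutions, in the presence of cusps. The results stated above are proved in Section \ref{proofs:sec}, and Section \ref{final:sec} discusses what is left open.

\section{Preliminaries}\label{prel:sec}
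Let $G={\rm PSL}_2(\mathbb C)$, with Lie algebra $\g$ and a left-invariant Riemannian distance $d$. Fix $o\in\Hy$. Write $M=\Gamma\backslash\Hy$ and $N=\Lambda\backslash\Hy$, and normalize the Haar measure by $\vol(\Gamma\backslash G)=1$. We may suppose $\Lambda\neq 1$, and we may replace $\Lambda$ with a finite-index subgroup.

\subsection{Pseudo-orbits}
Fix a finite generating set of $\Lambda$. A \emph{$\delta$-pseudo-orbit} is a map $g\colon\Lambda\to G$ such that $d(g(\lambda s),g(\lambda)s)\leqslant\delta$ for every $\lambda\in\Lambda$ and every generator $s$.

\begin{lemma}\label{stable:lemma}
For every $\vare>0$ there is $\delta>0$ such that every $\delta$-pseudo-orbit $g$ determines a $(1+\vare)$-bilipschitz homeomorphism $\Phi$ of $\Hy$ with $d(\Phi(\lambda o),g(\lambda)o)\leqslant\vare$. If $\lambda_0\in\Lambda$ and $\gamma\in G$ satisfy $g(\lambda_0\lambda)=\gamma g(\lambda)$ for all $\lambda$, then $\Phi\lambda_0=\gamma\Phi$.
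\end{lemma}
\begin{proof}
Take a $\Lambda$-invariant cocompact convex set $X\ni o$ with smooth strictly convex boundary, and a compactly supported smooth $\varrho\geqslant0$ with $\sum_\lambda\varrho(\lambda^{-1}p)=1$ on $X$. For $p\in X$ let $\Phi(p)$ be the projection to the hyperboloid of the vector
$$\sum\nolimits_\lambda\varrho(\lambda^{-1}p)\,g(\lambda)\lambda^{-1}p .$$
On the $\lambda$-translate of a compact fundamental domain, $\Phi$ is $C^2$-close to the isometry $g(\lambda)\lambda^{-1}$, uniformly in $\lambda$ and $g$. The pulled-back metric on $X$ is thus complete and hyperbolic with locally convex boundary, so $\Phi$ embeds $X$ as a convex set. Extend $\Phi$ along the normal rays. At distance $t$ from the boundary, the metric of the equidistant surface is that of the boundary deformed by $\cosh t+B\sinh t$, where $B$ is the shape operator. The two shape operators are close and uniformly positive, so the extension is almost isometric.
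\end{proof}

The limit set of $\Lambda$ has measure zero, and the boundary map of $\Phi$ is quasiconformal. Therefore, for small $\delta$:
\begin{itemize}
\item[(P1)] a horoball whose center lies outside a certain null set contains $g(\lambda)o$ for only finitely many $\lambda$;
\item[(P2)] geodesics in a fixed quasiconvex subgroup of $\Lambda$, and their translates, are mapped to uniform quasi-geodesics. So if their endpoints have depth at least $h$ in a horoball, all their points have depth at least $h-O(1)$.
\end{itemize}

\subsection{Kleinian groups}
The group $\Lambda$ is hyperbolic, and by a theorem of Thurston its finitely generated subgroups are quasiconvex \cite{Mor}. By \cite{Bro}, it is isomorphic to a convex cocompact subgroup of a cocompact lattice. By \cite{Ago}, that lattice is virtually fibered and its finitely generated subgroups are separable. So the same separability holds in $\Lambda$. The intersection of $\Lambda$ with a fiber group has infinite index in the latter, and hence is free. After passing to a finite-index subgroup, we get an epimorphism $\Lambda\to\Z$ with free kernel $K$. (If $\Lambda$ lies in the fiber group it is free, and any epimorphism will do.)

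\subsection{Modules over free groups}
Let $F$ be a finitely generated free group and $\calD(F)\supset\Q[F]$ its Linnell division ring \cite{Lin}. For a finitely presented $\Q[F]$-module $\calM$ put $\rk_F\calM=\dim\calD(F)\otimes_{\Q[F]}\calM$. We use three standard facts (see \cite{Lin,Jai}).
\begin{itemize}
\item If $F'<F$ has finite index then $\calD(F)=\calD(F')\otimes_{\Q[F']}\Q[F]$.
\item If $\calM$ embeds in a $\calD(F)$-vector space then ${\rm Tor}_1(\calD(F),\calM)=0$, and so $\rk_F\calM$ is the Euler characteristic of a finite free resolution of $\calM$.
\item The ring $\calD(F)$ embeds in the Malcev--Neumann series on $F$. Hence $\bigcap_j\calD(F_j)=\Q$ for every \emph{residual chain}, that is, every decreasing sequence of finite-index normal subgroups $F_j$ with trivial intersection.
\end{itemize}
A finitely generated $H<F$ is \emph{strictly compressed} if every subgroup properly containing it has larger rank. Such an $H$ is malnormal: if $x\notin H$ and $H\cap xHx^{-1}\neq1$, then $H*\Z\to\langle H,x\rangle$ is not injective, so $\langle H,x\rangle$ has rank at most that of $H$.

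\begin{teo}[\cite{Jai}, Corollary 1.4]\label{jaikin:teo}
If $H<F$ is strictly compressed, the kernel of the augmentation $\Q[F/H]\to\Q$ embeds in a $\calD(F)$-vector space.
\end{teo}

The next statement combines L\"uck approximation over $\mathbb C$ \cite[Theorem 1.3]{Jai2} with the twisting theorem \cite[Theorem 1.1]{BJ}, applied to a presentation matrix of $\calM$. Here $\dim_F$ is the von Neumann dimension.

\begin{teo}\label{luck:teo}
Let $\g$ be a finite-dimensional complex representation of $F$, and $F_j$ a residual chain. Then
$$\lim_j\frac{\dim\Hom_{F_j}(\calM,\g)}{[F:F_j]}=\dim_F\Hom_F(\calM,\ell^2F\otimes\g)=\dim\g\cdot\rk_F\calM .$$
\end{teo}

\section{Splittings}\label{split:sec}

\subsection{A compressed splitting}
The first lemma is a form of acylindrical accessibility, proved by Stallings folds as in \cite{Wei}.

\begin{lemma}\label{fold:lemma}
Let a group $K$ act without inversions on a tree $\calT$ whose quotient is a line, with edges numbered by \emph{levels} $j\in\Z$. Suppose that a non-trivial element fixes at most $p$ edges. If $L<K$ has $q$ generators, then for all but $4pq$ levels, $L$ acts freely on the edges of that level.
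\end{lemma}
\begin{proof}
For $J\subset\Z$ finite, let $\calT_J$ be $\calT$ with the edges of level in $J$ collapsed. Consider a finite graph of groups $\mathcal G$ with trivial edge groups, an epimorphism $\pi_1\mathcal G\to L$ injective on vertex groups, and an equivariant simplicial map from the Bass--Serre tree of $\mathcal G$ to $\calT_J$. We require:
\begin{itemize}
\item[$(*)$] no non-trivial element of a vertex group fixes an edge of $\calT_J$.
\end{itemize}
Start with $J=\emptyset$ and a subdivided rose. Let $c$ be $2b_1(\mathcal G)$ plus the number of non-trivial vertex groups, so that initially $c=2q$.

If the map is not injective, it collapses an edge or identifies two adjacent edges, which by $(*)$ lie in different orbits. Perform this collapse or fold, and replace the new vertex group with its image in $L$. The number of edges drops and the edge groups stay trivial. Either $c$ is unchanged and no new vertex group appears, or $c$ drops and one new vertex group appears. This group preserves a collapsed subtree, whose vertices project to an interval of the line. Adding to $J$ the $p$ levels on each side of the interval restores $(*)$.

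We end with an injective map and $|J|\leqslant 4pq$. An element of $L$ that fixes an edge of $\calT_J$ also fixes a vertex of the image subtree, so it is trivial by $(*)$.
\end{proof}

\begin{prop}\label{split:prop}
After passing to a finite-index subgroup, $\Lambda$ is an HNN extension with stable letter $t$, finitely generated free base $V$, and finitely generated edge groups $A$ and $A'=t^{-1}At$, such that $H=\langle A,zA'z^{-1}\rangle$ is strictly compressed in $V*\langle z\rangle$.
\end{prop}
\begin{proof}
Write $\Lambda=K\rtimes\langle t\rangle$. Call a finitely generated $A<K$ a \emph{cut} if, for some $n$, the group $K\rtimes\langle t^n\rangle$ is an HNN extension with stable letter $t^n$, finitely generated base in $K$, and edge groups $A$ and $t^{-n}At^n$. Cuts exist by \cite{BS}. Let $r$ be their minimal rank. In a free group, ascending chains of subgroups of bounded rank stabilize \cite{Tak}. So there is a cut $A$ that is maximal among those of rank $r$, and we may suppose $n=1$ for it.

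Now $K$ is the fundamental group of a line of groups, with edge groups $A_j=t^{-j}At^j$. As $A$ is quasiconvex it has finite height \cite{GMRS}, so Lemma \ref{fold:lemma} applies for some $p$. Fix $n>8pr+1$, let $V$ be the group of the segment between the edges $0$ and $n$, and put $A'=A_n$. Then $K\rtimes\langle t^n\rangle$ is an HNN extension of $V$. We rename $t^n$ as $t$, and make two observations.

(a) \emph{Both $A$ and $A'$ are strictly compressed in $V$.} If $A<L<V$ with $L$ finitely generated, then $L$ is a cut, with base $V*_{A'}t^{-1}Lt$. Symmetrically, if $A'<L<V$ then $tLt^{-1}$ is a cut. The claim follows from the choice of $A$.

(b) \emph{If $L<V$ contains $A$ and a $V$-conjugate of $A'$, its rank is at least $2r$.} Otherwise $L$ acts freely on the edges of some level $0<j<n$. Collapse all other levels. The two given subgroups fix vertices in different orbits, so they lie in two different factors of a free product decomposition of $L$. Each factor has rank at least $r$ by (a), a contradiction.

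Finally, let $L\supset H$ be finitely generated, and let it act on the Bass--Serre tree of $V*\langle z\rangle$. If the adjacent vertices $V$ and $zV$ lie in different $L$-orbits, then $(L\cap V)*(L\cap zVz^{-1})$ is a free factor of $L$. By (a), either $L=H$ or $L$ has rank larger than $2r$. If they lie in the same orbit, then $L\cap V$ satisfies the hypothesis of (b) and the quotient graph has a loop, so $L$ has rank larger than $2r$.
\end{proof}

\subsection{Configurations}
Let $S$ be a basis of $V$ and $T$ the Cayley tree, with edges $[v,vs]$. We generate $\Lambda$ by $S$ and $t^{-1}$. The edges of the Bass--Serre tree of $\Lambda$ at the vertex $V$ form the set of cosets
$$\calC=\{vA\}_{v\in V}\sqcup\{vt^{-1}A\}_{v\in V}\subset\Lambda/A .$$
As a $V$-set, $\calC\cong V/A\sqcup V/A'$ embeds in $(V*\langle z\rangle)/H$, as the orbits of $H$ and $z^{-1}H$. By malnormality, no non-trivial element of $V$ fixes two cosets of $\calC$.

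Let $T_A$ and $T_{t^{-1}A}$ be connected neighborhoods of $A$ and $A'$ in $T$, of positive radius, and put $T_{vC}=vT_C$. For a vertex or an edge $e$, let $I(e)$ be the finite set of cosets $C$ with $e\subset T_C$. For a subtree $W$ put $I(W)=\bigcup_{v\in W}I(v)$. We write
$$I=I(1),\qquad k=|I|,\qquad I_s=I([1,s]).$$
Then $I(v)=vI$, and $A,sA\in I_s$, and $t^{-1}A\in I$. If $C\neq D$, the map $v\mapsto(v^{-1}C,v^{-1}D)$ embeds $T_C\cap T_D$ in $I^2$. So there is $R$ with
\begin{equation}\label{overlap:eq}
{\rm diam}(T_C\cap T_D)\leqslant R\qquad\text{for all }C\neq D .
\end{equation}

A \emph{configuration} on $W$ is an element $(g_C)\in G^{I(W)}$. Its \emph{view} at $v$ is $(g_{vC}\,v)_{C\in I}\in G^I$, and its \emph{size} at $v$ is the diameter of the view. Its size at an edge $e$ is the larger of the diameters of $\{g_Cv\}_{C\in I(e)}$ for the two endpoints $v$. The group $G$ acts on the left and preserves sizes. The group $V$ acts on $G^\calC$ by $(v\cdot g)_{vC}=g_Cv^{-1}$.

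\subsection{Strategy of the proof}
By Lemma \ref{stable:lemma} it suffices to find a pseudo-orbit of $\Lambda$ that is periodic modulo $\Gamma$. We prescribe a family $\Theta$ of periodic pseudo-orbits of $A$, and try to place one of them along every coset in $\calC$ so that neighboring cosets stay close. Since $V$ is free, this is a system of linear equations on weights of $k$-tuples. Separability then allows us to glue along $t$.

An approximate solution comes from a random configuration whose views have a density. This density is positive near the diagonal, which lets us correct small errors. In a cusp there is no such room, because a finite solution has bounded height and must stop somewhere. We therefore solve the equations exactly in the cusps, giving each coset that goes very deep a pseudo-orbit of its own.

\section{Random configurations}\label{random:sec}

\subsection{The linear problem}
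Let $\calM$ be the kernel of the augmentation $\Q[\calC]\to\Q$. Let $P\subset\calM$ be spanned by the differences of the elements of $I$, so $\dim P=k-1$. Put $\beta=\chi(A)+\chi(A')-\chi(V)$.

\begin{lemma}\label{rank:lemma}
We have $\rk_V\calM=\beta$. There is a finite-index normal subgroup $V_1<V$ such that, for every $v\in V$,
$$\rk_{V_1}\big(\calM/\Q[V_1]vP\big)=[V:V_1]\beta-(k-1).$$
\end{lemma}
\begin{proof}
By Proposition \ref{split:prop} and Theorem \ref{jaikin:teo}, $\calM$ embeds in $\calD(V)\otimes\calM$. Its rank is therefore its Euler characteristic, which is $\beta$.

Fix a basis of $P$ and a residual chain $F_j$ of $V$. Consider the space of $\calD(F_j)$-linear relations among the basis elements in $\calD(V)\otimes\calM$. Its dimension is non-increasing in $j$. Once the dimension is constant, the reduced echelon basis of this space is independent of $j$, so its entries lie in $\bigcap\calD(F_j)=\Q$. Hence there are no relations for large $j$. Take $V_1=F_j$; by normality the same holds for $vP$.
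\end{proof}

\begin{lemma}\label{steer:lemma}
There are $L,\delta_0>0$ with the following property. Let $e$ be an edge, let $g\in G^{I(e)}$ have size $\delta\leqslant\delta_0$, and let $r'>0$. On either side of $e$ there is a finite subtree $W$, adjacent to $e$, and an extension of $g$ to $W$ such that:
\begin{itemize}
\item the size at every vertex of $W$ is at most $L\delta$;
\item at every boundary edge $e'\neq e$ of $W$ the size is less than $r'$, and $I(e')$ contains at most one coset of $I(e)$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{rank:lemma} and Theorem \ref{luck:teo}, the restriction map
$$\Hom_{V_1}(\calM,\ell^2V_1\otimes\g)\longrightarrow\Hom_\Q(P,\ell^2V_1\otimes\g)$$
has image of full von Neumann dimension, hence dense. Taking coefficients at $1\in V_1$, we find that every $u\in\g^I$ extends to $\g^\calC$ in such a way that
$$\sum_{v\in V}\ \sum_{C,D\in I(v)}\big|\Ad(v^{-1})(u_C-u_D)\big|^2<\infty .$$
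We choose the extension linearly in $u$.

Up to the two actions, $e$ is adjacent to $1$ and $g_C=\exp u_C$ with $|u|=O(\delta)$. Extend $g$ by exponentiating the extension of $u$, on the ball of radius $R'$ on the given side. The distance between $g_Cv$ and $g_Dv$ is $|\Ad(v^{-1})(u_C-u_D)|+O_{R'}(\delta^2)$. If we fix $R'$ large and then $\delta_0$ small, all sizes are $O(\delta)$ and those at the new boundary edges are at most $\delta/2$. Repeat the construction at each new boundary edge; different edges involve disjoint sets of new cosets. After enough steps we conclude by \eqref{overlap:eq}.
\end{proof}

\subsection{The non-linear problem}
A probability measure on $G\backslash G^I\cong G^{k-1}$ lifts to a $G$-invariant measure $m$ on $G^I$ whose projection to each factor is $\vol$. We call $m$ the \emph{view measure} of a random configuration if it lifts the law of the view at $1$.

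\begin{prop}\label{noise:prop}
For every $\vare>0$ there are $r,c>0$ with the following property. For every $\zeta>0$ there is a $V$-invariant random element of $G\backslash G^\calC$, of size less than $\vare$ at all vertices, whose view measure $m$ satisfies:
\begin{enumerate}
\item $m\geqslant c\,\vol^I$ on the tuples of diameter less than $r$;
\item there is a continuous $G$-invariant function $F\geqslant0$, compactly supported modulo $G$, such that every projection of $|m-F\vol^I|$ to $G$ is at most $\zeta\,\vol$.
\end{enumerate}
\end{prop}
\begin{proof}
Extend $V_1$ to a residual chain $V_j$ of $V$, and put $n_j=[V:V_j]$. Let $\calR_j$ be the set of $g\in G^\calC$ for which there is a homomorphism $\psi\colon V_j\to G$ with $g_{vC}\,v=\psi(v)g_C$ for all $v\in V_j$ and $C\in\calC$. Its elements are $V_j$-invariant modulo $G$. It contains the trivial configuration $\mathbf 1$, and $\calR_j\subset\calR_{j+1}$.

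The set $\calR_j$ is a complex algebraic variety. It has one $G$-valued variable for each basis element of $V_j$ and for each $V_j$-orbit in $\calC$. It has one $G$-valued equation for each basis element of each orbit stabilizer. Hence every irreducible component has dimension at least $3+3n_j\beta$. The views give morphisms $\pi_v\colon\calR_j\to G^{k-1}$, indexed by $v\in V_j\backslash V$. Say that $v$ is \emph{open} for a component $Z\ni\mathbf 1$ if $\pi_v$ maps every neighborhood of $\mathbf 1$ in $Z$ onto a neighborhood of the identity.

\emph{Claim: all but $o(n_j)$ views are open, uniformly in $Z$.} Fix a coset $V_1v$, and list its elements modulo $V_j$ as $v_1,\dots,v_p$. Put $Z_0=Z$, and let $Z_i$ be a component through $\mathbf 1$ of $Z_{i-1}\cap\pi_{v_i}^{-1}(1)$ of maximal dimension. The dimension drops by at most $3(k-1)$ at each step. When it drops by exactly this amount, $v_i$ is open, by the open mapping theorem for equidimensional holomorphic maps.

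A tangent vector to $Z_p$ at $\mathbf 1$ is an element $u\in\g^\calC$. Up to a constant, it is determined by its restriction to $\calM$, which is $V_j$-equivariant and vanishes on $\Q[V_1]vP$. By Lemma \ref{rank:lemma} and Theorem \ref{luck:teo},
$$\dim Z_p\leqslant 3n_j\beta-3(k-1)p+o(n_j).$$
So the drop is maximal at all but $o(n_j)$ steps, which proves the claim.

Fix $j$, a component $Z\subset\calR_j$ through $\mathbf 1$, and an open view $v_0$. Let $\mathcal O$ be the set of configurations of size less than $\vare$ everywhere; it is open in each $\calR_i$. Choose $r$ so that $\pi_{v_0}(Z\cap\mathcal O)$ contains the set $B$ of views of diameter less than $r$.

Given $\zeta'>0$, take $i>j$ large and a component $Z'\supset Z$ of $\calR_i$. All but $\zeta'n_i$ views are open for $Z'$. Let $\varpi\colon\hat Z\to Z'$ be a resolution of singularities. By Sard's theorem on the strata of $\varpi^{-1}(Z)$, near almost every point of $B$ the map $\pi_{v_0}\varpi$ has a smooth section $\sigma$ with values in $\varpi^{-1}(Z\cap\mathcal O)$. Cover $B$, up to a small set, by finitely many disjoint closed cubes on which $\sigma$ exists and has image in a chart. Push the Haar measure of each cube forward by $y\mapsto\sigma(y)+\delta x$, and average over $x$ in the unit ball of the chart. For small $\delta$ we get an absolutely continuous measure on $\hat Z$. Its image $\lambda$ in $Z'$ is carried by $\mathcal O$.

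If $v$ is open then $\pi_v\varpi$ is a submersion almost everywhere, so $\pi_{v*}\lambda$ is absolutely continuous. If $v\in V_jv_0$ then $\pi_v=\pi_{v_0}$ on $Z$. In that case $y\mapsto\pi_v\varpi(\sigma(y)+\delta x)$ is $C^1$-close to the identity, and we can make $\pi_{v*}\lambda$ as close as we like in total variation to the Haar measure of $B$. Consider the amount by which the average of these $\pi_{v*}\lambda$ falls short of the Haar measure of $B$. Lift this small measure to $Z\cap\mathcal O$ by a Borel section of $\pi_{v_0}$, and add it to $\lambda$.

Finally normalize $\lambda$, and translate it by a uniformly random element of $V/V_i$. The views in $V_jv_0$ make up a proportion $1/n_j$ of all views, which gives (1) with $c$ independent of $\zeta$. The singular part of the law of the view is arbitrarily small, and (2) follows because continuous functions are dense in $L^1$.
\end{proof}

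\section{The gluing equations}\label{weights:sec}

\subsection{Models and weights}
Fix a $\Gamma$-invariant family of disjoint horoballs, one for each parabolic point. The \emph{height} $h(x)$ of $x\in G$ is the depth of $xo$ in these horoballs, and is zero outside them. Then $e^h$ is integrable on $\Gamma\backslash G$. For each $\xi\in\Hom(\Gamma,\R)$ choose, linearly in $\xi$, a smooth function $U_\xi$ on $G$ with
$$U_\xi(\gamma x)=U_\xi(x)+\xi(\gamma),\qquad|dU_\xi|=O(e^h).$$
It suffices to integrate a closed 1-form on $M$ that is constant in the flat coordinates of each cusp. The group $G$ has no non-zero homomorphism to $\R$, so
\begin{equation}\label{flux:eq}
\int_{\Gamma\backslash G}\big(U_\xi(xy)-U_\xi(x)\big)\,dx=0\qquad\text{for all }y\in G .
\end{equation}

Fix a basis of $A$. A \emph{model} is a countable set $\Theta$ with a free left $\Gamma$-action, a commuting right $A$-action, a $\Gamma$-equivariant map $f\colon\Theta\to G$, and a function $w>0$ that is invariant under both actions and summable on $\Gamma\backslash\Theta$. It is \emph{finite} if $\Gamma\backslash\Theta$ is. Its \emph{error} is the supremum of $d(f(\theta a),f(\theta)a)$ over $\theta\in\Theta$ and $a$ in the basis. Its \emph{flux} is the element of $\Hom(A,H_1(\Gamma;\R))$ defined by
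$$(a,\xi)\longmapsto\sum_{\theta\in\Gamma\backslash\Theta}w(\theta)\big(U_\xi(f(\theta a))-U_\xi(f(\theta))\big).$$
We always assume that $w\,e^{h\circ f}$ is summable, so that all flux sums converge.

For $J\subset\calC$ finite, let $\Theta^J$ be the set of $A$-equivariant maps $\theta\colon\bigcup_{C\in J}C\to\Theta$. Choose elements $c_C\in C$, with $c_A=1$ and $c_{t^{-1}A}=t^{-1}$. Then $\theta$ is the same as the tuple $\theta_C=\theta(c_C)$. Its \emph{positions} $x_C=f(\theta_C)c_C^{-1}$ form a configuration, and so it has a size. The \emph{view} at $v$ of $\theta\in\Theta^{I(W)}$ is the map $c\mapsto\theta(vc)$, an element of $\Theta^I$.

A \emph{weight} is a $\Gamma$-invariant real function on $\Theta^J$, summable modulo $\Gamma$. Its \emph{marginals} are obtained by summing out coordinates; those on a single coordinate are its \emph{point marginals}. For a weight $\mu$ on $\Theta^I$, let $\partial_s\mu$ be its marginal on $I_s$ minus its marginal on $s^{-1}I_s$, the latter being transported to $\Theta^{I_s}$ by $s$. The \emph{gluing equations} are
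$$\partial\mu=(\partial_s\mu)_{s\in S}=0 .$$
If $W$ is a finite subtree and $b$ is a weight on $\Theta^{I(W)}$, let $[b]_W$ be the sum of its push-forwards by the views at the vertices of $W$. Interior edges cancel, so:
\begin{equation}\label{stokes:eq}
\partial[b]_W=\sum_{e\in\partial W}\pm\,\big(\text{marginal of $b$ on $I(e)$, translated to some }I_s\big),
\end{equation}
where the sign is $+$ when $e$ points out of $W$. The \emph{flux} of a weight $\mu$ between $C$ and $D$ is the element of $H_1(\Gamma;\R)$ defined by
$$\xi\longmapsto\sum_{\theta\in\Gamma\backslash\Theta^J}\mu(\theta)\big(U_\xi(f(\theta_D))-U_\xi(f(\theta_C))\big).$$

\subsection{Correction}
A subset of $G$ is \emph{cocompact} if it is $\Gamma$-invariant with compact quotient. A point of $\Theta$, or a tuple, lies \emph{over} such a set if $f$ maps it, or each of its coordinates, into the set.

\begin{prop}\label{correct:prop}
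Let $\vare$ be small, let $0<r<\vare$ and $c>0$, and let $X\subset G$ be cocompact. Consider a sequence of models $\Theta$ of error at most $\vare$. Suppose that each has a finite submodel $\Theta^0$, whose points are called \emph{ordinary}, and a weight $\mu\geqslant0$ on $\Theta^I$ of size at most $\vare$. Suppose that along the sequence:
\begin{enumerate}
\item the error of $\Theta^0$ tends to $0$, and $f_*(w|_{\Theta^0})\to\vol$ vaguely;
\item $\mu\geqslant c\,w^{\otimes I}$ on ordinary tuples of size less than $r$;
\item $\partial\mu$ is supported on ordinary tuples over $X$, and the point marginals of $|\partial\mu|$ are $o(1)w$;
\item the point marginals of $\mu$ are $(1+o(1))w$, and equal $w$ except at ordinary points over $X$;
\item the flux of $\Theta$ is zero and the fluxes of $\mu$ are $o(1)$.
\end{enumerate}
Then eventually $\mu$ can be changed on ordinary tuples into a non-negative solution of $\partial\mu=0$, of size $O(\vare)$, with all point marginals equal to $w$.
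\end{prop}
\begin{proof}
Call a weight on $\Theta^J$ \emph{negligible} if it is supported on ordinary tuples over a fixed cocompact set and is bounded by $o(1)w^{\otimes J}$. We will add to $\mu$ one non-negative weight, and some negligible weights of size less than $r$. By (2) the result is non-negative. Fix $r'\ll r_1\ll r$.

For a fixed non-empty bounded open set $B\subset G$ and a coset $C$, let $\nu_{B}$ be the probability measure proportional to $w$ on the ordinary points whose position, as $C$-coordinate, lies in $B$. By (1) it is $O(w)$. Finitely supported functions are turned into weights by summing their $\Gamma$-translates.

\emph{Step 1: we make $\partial\mu$ negligible and of size less than $r'$.} The positions of the tuples in the support of $\partial_s\mu$ range in a set that is compact modulo $\Gamma$. For each position, Lemma \ref{steer:lemma} gives an extension on either side of $[1,s]$, and its conclusions persist when all coordinates move in small balls. So we can split the positive and negative parts of $\partial_s\mu$ into boundedly many pieces. Each piece $b$ comes with a subtree $W$ and with a ball $B_E$ for every new coset $E$. We take $W$ on the side of $s$ for positive pieces, and on the side of $1$ for negative ones.

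Add $[\,|b|\otimes\bigotimes_E\nu_{B_E}]_W$ to $\mu$. By \eqref{stokes:eq} this cancels $b$, and creates terms at the other boundary edges. Each of these has size less than $r'$ and involves at most one coordinate of $b$, so it is negligible by (3). The added weight has size $O(\vare)$ and point marginals $o(1)w$. Thus (4) and (5) still hold, with a larger $X$.

\emph{Step 2: we make the point marginals equal to $w$ and the fluxes zero.} By a \emph{cover of radius $\rho$} we mean a locally finite $\Gamma$-invariant cover of $G$ by $\rho$-balls $B_\alpha$, indexed by a free $\Gamma$-set, with an invariant partition into sets $P_\alpha$ contained in the concentric $\rho/2$-balls. Take one of radius $r'$, and write $\nu_\alpha=\nu_{B_\alpha}$.

Let $g_C$ be the $C$-marginal of $\mu$ minus $w$. Its total mass does not depend on $C$. For every $C$ and $\alpha$, subtract from $\mu$ the product of $1_{P_\alpha}g_C$ with $\nu_\alpha$ in all other coordinates. Now each $g_C$ is a combination of boundedly many orbits of the $\nu_\alpha$, with coefficients $o(1)$. A multiple of $\nu_\alpha^{\otimes I}$ makes the total mass zero.

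If $B_\alpha$ meets $B_\beta$, the weight that is $\nu_\beta-\nu_\alpha$ in the coordinate $C$ and $\nu_\alpha$ in the others changes only the $C$-marginal. As $G$ is connected, such weights remove $g_C$. Their sum along a chain of balls from $\alpha$ to $\gamma\alpha$ has zero point marginals. Its flux from any other coset to $C$ is $[\gamma]$, and its flux between two other cosets is zero. So we can remove the fluxes too. All the weights used are negligible and have size $O(r')$.

\emph{Step 3: we decompose $b=\partial_s\mu$.} The weight $b$ is negligible, of size less than $r_1/2$. Its point marginals vanish because $w$ is $A$-invariant. Transporting by $s$ changes a flux of $\mu$ by the difference of two values of the flux of $\Theta$, so the fluxes of $b$ vanish as well. Take a cover of radius $r_1$. We claim that
$$b=\sum\nolimits_\alpha b_\alpha$$
for an equivariant negligible family, where $b_\alpha$ has all positions in $B_\alpha$ and has zero point marginals.

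Start by letting $b_\alpha$ be the part of $b$ where $x_A\in P_\alpha$. Write $\nu_{\alpha\beta}$ and $\nu_{\alpha\beta\kappa}$ for the measures associated with non-empty double and triple intersections. By moving multiples of $\nu_{\alpha\beta}^{\otimes I_s}$ from $b_\alpha$ to $b_\beta$, we arrange that every $b_\alpha$ has total mass zero. Let $g_{\alpha}^C$ be its $C$-marginal. Since $\sum_\alpha g_\alpha^C=0$, we have
$$g_\alpha^C=\sum\nolimits_\beta k^C_{\alpha\beta},\qquad k^C_{\alpha\beta}=1_{P_\beta}\,g^C_\alpha-1_{P_\alpha}\,g^C_\beta .$$
The total masses $z^C_{\alpha\beta}$ of the $k^C_{\alpha\beta}$ form a 1-cycle $z^C$ in $\Gamma\backslash\mathcal N$, where $\mathcal N$ is the nerve of the cover.

The group $H^1(\mathcal N;\R)$ injects into $H^1(G;\R)=0$. So a 1-cocycle of $\Gamma\backslash\mathcal N$ has the form $u_\beta-u_\alpha$, with $u_{\gamma\alpha}=u_\alpha+\xi(\gamma)$ for some $\xi$. Let $U$ be the function equal to $u_\alpha$ on $P_\alpha$. The point marginals of $b$ vanish, so its flux may be computed with $U(x_C)$ in place of $U_\xi(f(\theta_C))$. This shows that the cocycle evaluates on $z^C-z^A$ as the flux of $b$ between $A$ and $C$, which is zero.

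Hence $z^C-z^A$ bounds a 2-chain $y^C$. The cycle is $o(1)$ and lies in a fixed finite subcomplex, so the same can be required of $y^C$. Subtract $\sum_\kappa y^C_{\alpha\beta\kappa}\nu_{\alpha\beta\kappa}$ from $k^C_{\alpha\beta}$. This preserves antisymmetry and the sums over $\beta$, and all the $z^C$ become equal to one cycle $z$. The weight
$$k_{\alpha\beta}=\sum_{C\in I_s}k^C_{\alpha\beta}\otimes\nu_{\alpha\beta}^{\otimes(I_s\setminus C)}-(|I_s|-1)\,z_{\alpha\beta}\,\nu_{\alpha\beta}^{\otimes I_s}$$
is antisymmetric in $\alpha,\beta$ and has point marginals $k^C_{\alpha\beta}$. Replacing $b_\alpha$ with $b_\alpha-\sum_\beta k_{\alpha\beta}$ proves the claim.

\emph{Step 4: we remove $b_\alpha$.} Let $\mathsf E_C$ sum out the coordinate $C$ and replace it with $\nu_\alpha$. Consider the Hoeffding decomposition
$$b_\alpha=\sum_{J\subset I_s}\ \prod_{C\in J}(1-\mathsf E_C)\prod_{C\notin J}\mathsf E_C\ b_\alpha .$$
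The terms with $|J|\leqslant1$ vanish. For any other term $b'$, pick two cosets $C,D\in J$; summing out either of them kills $b'$. Let $W$ be the part of $T_C\cap T_D$ on the side of $1$. It is finite by \eqref{overlap:eq}. Extend $b'$ to $I(W)$ by using $\nu_\alpha$ in all new coordinates.

Every boundary edge of $W$ other than $[1,s]$ misses $C$ or $D$, so $\partial[b']_W=b'$ by \eqref{stokes:eq}. The weight $[b']_W$ is negligible, has zero point marginals, and has size $O(r_1)<r$. Subtracting all these weights from $\mu$ concludes the proof.
\end{proof}

\section{Cusps}\label{cusps:sec}
This section is devoted to the following statement.

\begin{prop}\label{solution:prop}
For every small $\vare>0$ there is a finite model $\Theta$ of error $O(\vare)$, and a non-zero weight $\mu\geqslant0$ on $\Theta^I$ of size $O(\vare)$, such that $\partial\mu=0$ and the point marginals of $\mu$ at $A$ and at $t^{-1}A$ agree.
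\end{prop}

If $M$ is closed there are no pieces and no patches below, and the proof is much shorter.

\subsection{Cells}
Fix $\vare$, the constants $r<\vare$ and $c$ of Proposition \ref{noise:prop}, and heights $1\ll h_1\ll h_2$. Call $x\in G$ \emph{thin} if $h(x)>h_1$. Its \emph{piece} is the component of $1$ in the subset $\{a : h(xa)>h_1\}$ of the Cayley tree of $A$. A piece stays in one horoball, and it is finite for almost every $x$ by (P1).

Given $\eta>0$, take a locally finite $\Gamma$-invariant partition of $G$ into sets of diameter less than $\eta$, permuted freely by $\Gamma$, each of them thin or disjoint from the thin part. Subdivide the thin sets according to the piece of $x$ and to the sets that contain $xa$ for $a$ in the piece. We discard null sets and call the resulting sets \emph{cells}. If $Q$ is a thin cell and $a$ lies in its piece, then $Qa$ is a cell. These cells and their $\Gamma$-translates form a \emph{type}. Choose base points $f(Q)\in Q$ equivariantly, with $f(Qa)=f(Q)a$ within a piece.

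We will declare \emph{good} all cells that are not thin, and those of finitely many types. The other cells are \emph{bad}. The number
$$\tau=\int_{\Gamma\backslash\{\text{bad cells}\}}e^h$$
can be made as small as we like.

\subsection{Two kinds of models}

\begin{lemma}\label{ordinary:lemma}
Given $\eta$, there are $\tau_0>0$ and finitely many types with the following property. Suppose that these types are good and $\tau<\tau_0$. Then every element of $\Hom(A,H_1(\Gamma;\R))$ of norm less than $\tau_0$ is the flux of a finite model $\Theta^0$ of error $O(\eta)$, equipped with a $\Gamma$-equivariant map to the good cells, such that:
\begin{itemize}
\item the points above $Q$ have image $f(Q)$ and total weight $\vol(Q)$;
\item if $Q$ is higher than $h_1+O(1)$ and $\theta$ lies above $Q$, then $\theta a^{\pm1}$ lies above $Qa^{\pm1}$ for every basis element $a$.
\end{itemize}
\end{lemma}
\begin{proof}
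For each basis element $a$, consider the directed graph on the cells in which the arrow $Q\to Q'$ has mass $\vol(Qa\cap Q')$. The in-degree and the out-degree of $Q$ are $\vol(Q)$. Define the flux of such a graph by summing $U_\xi(f(Q'))-U_\xi(f(Q))$ over the arrows. It vanishes by \eqref{flux:eq}, because replacing points by base points changes $U_\xi$ by an integrable $\Gamma$-invariant function.

Delete the bad cells. This changes the flux by $O(\tau)$. It creates deficits of in-degree and of out-degree, of the same total mass, which is at most $\tau$. An arrow between a good cell and a bad cell cannot have two thin ends. So the deficits lie in a connected set $X_1=\{h\leqslant h_1+O(1)\}$.

Fix in advance finitely many orbits of arrows whose heads are $\eta$-dense in $X_1$, and require their cells to be good. Let $Q$ lack out-degree and $Q'$ lack in-degree. Choose fixed arrows $Q_i\to Q_i'$ such that consecutive points of
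$$f(Q)a,\ f(Q_1'),\ \dots,\ f(Q_l'),\ f(Q')$$
are $O(\eta)$-close, using each orbit at most once and translating $Q'$ by $\Gamma$ if needed. Move a small mass from these arrows to
\begin{equation}\label{shift:eq}
Q\to Q_1',\quad Q_1\to Q_2',\quad\dots,\quad Q_l\to Q' .
\end{equation}
This reduces the two deficits and changes no other degree. If $\tau$ is small enough we remove all deficits in this way, changing the flux by $O_\eta(\tau)$. We can also take mass from a fixed arrow $Q\to Q'$ and reconnect $Q$ to $\gamma Q'$ by the same move. This changes the flux by a positive multiple of $[\gamma]$, for $\gamma$ in a symmetric generating set. So we can reach any small flux.

The masses now solve a finite homogeneous linear system with integer coefficients: for each good cell, the in-degrees and out-degrees for all $a$ are equal. They are thus a positive combination of non-negative integer solutions. As in \cite{Bow}, an integer solution gives a finite model: take as many copies of each cell as its degree, and match them along the arrows. Let $\Theta^0$ be the union of these models, weighted by the coefficients.
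\end{proof}

\begin{lemma}\label{private:lemma}
There is a cocompact set $X_0$, depending only on $\vare$, with the following property. Every finite piece $\Pi$ of a thin point $x$ embeds in a finite model of error at most $\vare$, with $f(a)=xa$ for $a\in\Pi$. The model contains $\Gamma\times\Pi$, has $O_\vare(|\Pi|)$ orbits, and its other points lie over $X_0$.
\end{lemma}
\begin{proof}
Lemma \ref{ordinary:lemma}, with $\eta$ a small multiple of $\vare$, gives a fixed finite model whose points are dense enough in $X_1$. For each basis element $a$, the piece $\Pi$ lacks as many outgoing as incoming $a$-arrows, all of them near $X_1$. Pair them. For each pair take a new copy of the fixed model and apply the move \eqref{shift:eq}.
\end{proof}

\subsection{Patches}
We now construct a sequence as in Proposition \ref{correct:prop}. For its $n$-th term, apply Proposition \ref{noise:prop} with $\zeta=1/n$. Then choose $\eta$ very small with respect to $F$. Finally choose the good cells so that $\tau$ is very small with respect to $F$ and $\eta$. From now on, implicit constants may depend on $\vare$ and $\Gamma$, except in the size bounds $O(\vare)$.

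Place independent copies of the random configuration at all vertices of the Bass--Serre tree of $\Lambda$. Adjacent vertices share exactly one coset, so we get a $\Lambda$-invariant random element of $G\backslash G^{\Lambda/A}$. Using the Haar measure, lift it to a $\Lambda$-invariant random element $g$ of $\Gamma\backslash G^{\Lambda/A}$. Its view at $1$ has law $m$. The map $g(\lambda)=g_{\lambda A}\lambda$ is an $O(\vare)$-pseudo-orbit. By (P1), almost surely every horoball contains only finitely many of the points $g(\lambda)o$.

Fix a horoball. In each coset $\lambda V$, viewed as a copy of $T$, take the convex hull $W$ of the elements at depth more than $h_2$ in it. Finitely many of these subtrees are non-empty. By (P2) their vertices have depth at least $h_2-O(1)$. Let $C$ be a coset in one of the sets $I(W)$. By (P2) again, the points of $C$ near these subtrees are joined in $C$ by paths of depth at least $h_2-O(1)$. So they lie in a single piece, and we call $C$ good or bad according to the type of this piece.

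The subtrees $W$, together with the cells met by these pieces, form a \emph{patch}. Up to $\Gamma\times\Lambda$ there are countably many patches, and they have trivial stabilizers. By invariance, the probability that $1$ is a given vertex of a given patch $p$ is a number $\pi(p)$ that does not depend on the vertex. A \emph{box} is a set of tuples in $G^I$ for which the cell of each $g_Cc_C$ is prescribed. Counting occurrences in the same way, we get:
\begin{itemize}
\item[(a)] the sum of $\pi(p)$ over all vertices of patches whose view lies in the $\Gamma$-orbit of a given box is at most $m(\text{box})$, with equality if the box is higher than $h_2+O(1)$;
\item[(b)] $\sum_p\pi(p)\sum e^h=O(\tau)$, where the inner sum runs over the points of the bad pieces of $p$.
\end{itemize}

For each patch $p$ and each bad coset of it, apply Lemma \ref{private:lemma} to the corresponding piece, and give the resulting \emph{private} model the constant weight $\pi(p)$. By (b), the total weight and the total flux of the private models are $O(\tau)$. Take $\Theta^0$ from Lemma \ref{ordinary:lemma} with the opposite flux. Let $\Theta$ be the union of $\Theta^0$ and all private models. Its flux is zero, and hypothesis (1) of Proposition \ref{correct:prop} holds.

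\subsection{The approximate solution}
We define $\mu=\mu^0+\sum_p\mu^p$. The weight $\mu^0$ lives on ordinary tuples. If $\theta_C$ lies above the cell $Q_C$, and these cells define the box $\mathbf Q$, put
$$\mu^0(\theta)=m(\mathbf Q)\prod_{C\in I}\frac{w(\theta_C)}{\vol(Q_C)} .$$

The weight $\mu^p$ lives on tuples that have a coordinate in a private model of $p$. To define it, choose equivariantly a vertex of $T_C\cap T_E$ for every intersecting pair $C\neq E$. Suppose that $C$ carries a private point. A \emph{companion} on $E$ is a random ordinary point, chosen proportionally to $w$ among those whose position at the chosen vertex is $\vare$-close to that of $C$. We use this only over a fixed cocompact set, where the law of a companion is $O(w)$. A \emph{slot} is a pair consisting of a private point and a coset $C\in I$. The \emph{product law} of a slot puts the point at $C$, and independent companions on all other cosets of $I$.

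Let $W$ be one of the subtrees of $p$. Enlarge it to $W^+$ by adding, for each bad $C\in I(W)$, the vertices of $T_C$ within distance $2R+2$ of $W$. We define a random element of $\Theta^{I(W^+)}$.
\begin{itemize}
\item A bad coset of $I(W)$ is mapped to its private model, extending the embedding of its piece.
\item A good coset of $I(W)$ receives an independent ordinary point above the prescribed cell, chosen proportionally to $w$. By Lemma \ref{ordinary:lemma}, it does not matter at which vertex of $W$ this is done.
\item Any other coset $E\in I(W^+)$ receives an independent companion of a bad coset $C\in I(W)$ such that $T_C$ contains the vertex of $T_E$ closest to $W$.
\end{itemize}
A vertex of $W^+$ that lies in $T_C$, with $C\in I(W)$ bad, \emph{occupies} a slot of the private model of $C$. Distinct vertices occupy distinct slots. Let $\mu^p$ be $\pi(p)$ times the following sum: the laws of the views at all vertices of the subtrees $W^+$ that occupy some slot, plus the product laws of all unoccupied slots.

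The added vertices and the unoccupied slots lie over a fixed cocompact set, because a slot higher than $h_2+O(1)$ is occupied by a vertex of some $W$. All tuples have size $O(\vare)$, by \eqref{overlap:eq}.

\begin{lemma}\label{exact:lemma}
Each $\partial\mu^p$ vanishes on tuples with a private coordinate, and the point marginals of $\mu^p$ equal $w$ on the private models of $p$. Outside a fixed cocompact set $X$, we have $\partial\mu=0$ and the point marginals of $\mu$ equal $w$.
\end{lemma}
\begin{proof}
Every slot is used exactly once, which gives the marginals on private points. Consider an edge in $T_C$, where $C$ carries a private point. If both its endpoints are unoccupied, or both lie in the same $W^+$, then they induce the same law on the edge. Otherwise it is a boundary edge of some $W^+$, at distance more than $2R$ from $W$. By \eqref{overlap:eq}, $C$ is the only coset of $I(W)$ on this edge, and all the others received independent companions of $C$. This is the law induced by the product law on the other side.

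Outside a suitable $X$, by (a), the weight $\mu$ equals the sum over all patches of $\pi(p)$ times the laws of the views at \emph{all} vertices of the subtrees $W$. The ordinary views are accounted for by $\mu^0$, and the others by $\mu^p$. The boundary edges of the subtrees have height at most $h_2+O(1)$, so $\partial\mu=0$ outside $X$ by \eqref{stokes:eq}. The point marginals there equal $w$ because $m$ projects to $\vol$.
\end{proof}

\begin{lemma}
The sequence $(\Theta,\mu)$ satisfies the hypotheses of Proposition \ref{correct:prop}, with $O(\vare)$ in place of $\vare$ and $r/2$ in place of $r$.
\end{lemma}
\begin{proof}
We have seen (1), and (2) follows from Proposition \ref{noise:prop}(1). By Lemma \ref{exact:lemma}, it remains to prove the estimates in (3) and (4) at ordinary points over $X$, and the estimate in (5).

Let $Q$ be a good cell in a fixed cocompact set. By Proposition \ref{noise:prop}(2), the boxes that have $Q$ in a given coordinate and also contain a bad cell have $m$-measure at most
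\begin{equation}\label{rare:eq}
\big(\zeta+O(\tau\|F\|_\infty)\big)\vol(Q)=o(1)\vol(Q).
\end{equation}
So the point marginals of $\mu^0$ are $(1-o(1))w$ over $X$. Those of $\sum\mu^p$ are $o(1)w$ at ordinary points over $X$, for two reasons. For good cosets of some $I(W)$ this follows from (a) and \eqref{rare:eq}, applied at the closest vertex of $W$. For companions it holds because $\sum\mu^p$ has total mass $O(\tau)$. This proves (4), and it reduces (3) to an estimate on $\partial\mu^0$.

Let $\mu'$ be the weight $F(x)\,w^{\otimes I}$ on ordinary tuples, where $x$ is the tuple of positions. By Proposition \ref{noise:prop}(2) and the uniform continuity of $F$, the point marginals of $|\mu^0-\mu'|$ are $o(1)w$. By the choice of $\eta$ and $\tau$, the density of $\partial_s\mu'$ with respect to $w^{\otimes I_s}$ is uniformly close, over $X$, to the difference of the two corresponding marginals of $F$. The two marginals of $m$ agree, by $V$-invariance. So the absolute value of that difference has projections at most $2\zeta\,\vol$. This proves (3).

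Finally, the analogues of the fluxes for $m$ vanish, by \eqref{flux:eq} and $G$-invariance. Passing to base points changes them by $O(\eta)$. Removing the boxes with a bad cell changes them by $O(\tau)$, and so does adding $\sum\mu^p$, by (b). This proves (5).
\end{proof}

\begin{proof}[Proof of Proposition \ref{solution:prop}]
Proposition \ref{correct:prop} gives a solution $\mu^1+\sum_p\mu^p$ of the required equations, where $\mu^1\geqslant0$ is a non-zero weight on ordinary tuples. It may involve infinitely many patches.

By Lemma \ref{exact:lemma}, each $\mu^p$ satisfies by itself all the equations that involve private points. The remaining equations are finite in number modulo $\Gamma$. Let $e_p$ be the vector by which $\mu^p$ fails to satisfy them. The series $\sum e_p$ converges absolutely. Its sum lies in the relative interior of the convex cone generated by the $e_p$, because a supporting functional that vanishes on the sum vanishes on every $e_p$. As in \cite{Bow}, the sum is therefore a non-negative combination of finitely many $e_p$. Replace $\sum\mu^p$ with the corresponding finite combination, and discard the private models that are no longer used.
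\end{proof}

\section{Proofs of the main results}\label{proofs:sec}

\begin{proof}[Proof of Theorem \ref{main:teo}]
Take $\Theta$ and $\mu$ from Proposition \ref{solution:prop}. The equations on $\mu$ form a finite homogeneous system with integer coefficients, so we may suppose that $\mu$ has integer values. Let $\Omega$ be the free $\Gamma$-set that contains $\mu(\theta)$ copies of each $\theta\in\Theta^I$, and write $\theta_\omega$ for the tuple of $\omega\in\Omega$. Since $\partial_s\mu=0$, there is a $\Gamma$-equivariant permutation $\omega\mapsto\omega s$ with
$$\theta_{\omega s}(c)=\theta_\omega(sc)\qquad\text{whenever }scA\in I_s .$$
These permutations define a right action of $V$. Put $\alpha(\omega)=\theta_\omega(1)$ and $\alpha'(\omega)=\theta_\omega(t^{-1})$. The subtrees $T_A$ and $T_{t^{-1}A}$ are connected, so for $a\in A$ and $a'=t^{-1}at$ we have
$$\alpha(\omega a)=\alpha(\omega)a,\qquad\alpha'(\omega a')=\alpha'(\omega)a .$$
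Moreover the fibers of $\alpha$ and $\alpha'$ over each point of $\Theta$ have the same cardinality.

By separability, there is a finite quotient $\bar\Lambda$ of $\Lambda$ such that the action of $V$ on $\Gamma\backslash\Omega$ factors through the image of $V$ in $\bar\Lambda$. Replace $\Omega$ with $\Omega\times\bar\Lambda$, where $V$ acts diagonally. The image $\bar A$ of $A$ in $\bar\Lambda$ now acts freely on $\Gamma\backslash\Omega$ in two ways, through $a$ and through $a'$. Two free $\bar A$-sets over the same base, with fibers of equal cardinalities, are isomorphic over that base. Lifting such an isomorphism, we get a $\Gamma$-equivariant permutation $\omega\mapsto\omega t$ of $\Omega$ with
$$(\omega a)t=(\omega t)a',\qquad\alpha'(\omega t)=\alpha(\omega).$$
So $\Lambda$ acts on $\Omega$, commuting with $\Gamma$.

Fix $\omega_0\in\Omega$ and put $g(\lambda)=f(\alpha(\omega_0\lambda))$. We have $\alpha(\omega s)=\theta_\omega(s)$ and $\alpha(\omega t^{-1})=\theta_\omega(t^{-1})$. The sizes of the tuples and the error of $\Theta$ are $O(\vare)$, so $g$ is an $O(\vare)$-pseudo-orbit. The stabilizer $\Lambda'$ of $\Gamma\omega_0$ has finite index in $\Lambda$. The equation $\omega_0\lambda'=\psi(\lambda')\omega_0$ defines a homomorphism $\psi\colon\Lambda'\to\Gamma$, and $g(\lambda'\lambda)=\psi(\lambda')g(\lambda)$.

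By Lemma \ref{stable:lemma}, $\Lambda'$ is conjugate to $\psi(\Lambda')<\Gamma$ by a homeomorphism of $\Hy$ whose bilipschitz constant tends to $1$ as $\vare\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups:cor}]
By Thurston's hyperbolization theorem \cite{Mor}, the interior of $Y$ has a convex cocompact structure of infinite volume. Apply Theorem \ref{main:teo} to a torsion-free finite-index subgroup of the lattice. Conversely, by Scott's core theorem, every torsion-free finitely generated infinite-index subgroup of a lattice that does not contain $\Z^2$ is the fundamental group of such a $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform:teo}]
Let $N_i$ be a tower of finite coverings of $N$ such that every finite covering is covered by some $N_i$. Suppose that $N_i$ fails for a manifold $M_i$ of volume at most $v$. By the J{\o}rgensen--Thurston theory \cite{Thu}, after passing to a subsequence there are a lattice $\Gamma$ and homomorphisms $\rho_i\colon\Gamma\to\pi_1(M_i)<G$ that converge to the inclusion. (The lattice has cusps unless the sequence is eventually constant.)

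By Theorem \ref{main:teo}, a finite-index subgroup of $\Lambda$ is conjugate to some $\Lambda''<\Gamma$ by an almost isometric map. The restrictions of $\rho_i$ to the convex cocompact group $\Lambda''$ are $\delta_i$-pseudo-orbits with $\delta_i\to0$. By Lemma \ref{stable:lemma}, one finite covering of $N$ works for all large $i$. So does every further finite covering, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cut:cor}]
The covering of the closed manifold that corresponds to $\pi_1(Y)$ is convex cocompact, has infinite volume, and contains a copy of $Y$. Apply Theorem \ref{uniform:teo} to it, with $v$ the volume of the figure-eight knot complement. We get one finite covering of $Y$ that embeds as required in a covering of the knot complement, and in a covering of each of its hyperbolic Dehn fillings. These coverings can be made finite, by subgroup separability \cite{Ago,Wis} and Scott's criterion \cite{Sco}. Finally, a finite covering of the filling along a slope longer than $l$ lies in $\mathcal H_l$.
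\end{proof}

\section{Concluding remarks}\label{final:sec}

\subsection{Closed manifolds}
The hypothesis of infinite volume cannot be removed from Theorem \ref{main:teo}. By Mostow rigidity, a closed $N$ satisfies the conclusion only if it is commensurable with $M$. The hypothesis enters through Proposition \ref{split:prop}, which forces $\beta>0$ and so gives the cosets a positive density of deformations. For a fibered closed manifold the analogous splitting has $V=A=A'$, and there are no such deformations.

For the same reason our method does not answer Question \ref{ffm:quest}: the two sides of the cut in Corollary \ref{cut:cor} cannot be glued back. The freedom to vary the filling slopes would have to replace Proposition \ref{noise:prop}.

\subsection{Cusps on both sides}
We have allowed cusps in $M$, but not in $N$.

\begin{quest}
Does Theorem \ref{main:teo} hold when $N$ is geometrically finite of infinite volume, provided that $M$ has a cusp?
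\end{quest}

A positive answer would show that all non-uniform lattices have the same finitely generated infinite-index subgroups up to abstract commensurability, including those that contain $\Z^2$.

\begin{thebibliography}{99}
\bibitem{Ago} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.
\bibitem{BS} R.~Bieri, R.~Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. \textbf{53} (1978), 258--278.
\bibitem{BJ} J.~Boschheidgen, A.~Jaikin-Zapirain, \emph{Twisted $L^2$-Betti numbers for sofic groups}, {\tt arXiv:2201.03268}.
\bibitem{Bow} L.~Bowen, \emph{Free groups in lattices}, Geom. Topol. \textbf{13} (2009), 3021--3054.
\bibitem{Bro} R.~Brooks, \emph{Circle packings and co-compact extensions of Kleinian groups}, Invent. Math. \textbf{86} (1986), 461--469.
\bibitem{CF} D.~Cooper, D.~Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. \textbf{23} (2019), 241--298.
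\bibitem{FFM} S.~Francaviglia, R.~Frigerio, B.~Martelli, \emph{Stable complexity and simplicial volume of manifolds}, J. Topol. \textbf{5} (2012), 977--1010.
\bibitem{FLPS} R.~Frigerio, C.~L\"oh, C.~Pagliantini, R.~Sauer, \emph{Integral foliated simplicial volume of aspherical manifolds}, Israel J. Math. \textbf{216} (2016), 707--751.
\bibitem{GMRS} R.~Gitik, M.~Mitra, E.~Rips, M.~Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. \textbf{350} (1998), 321--329.
\bibitem{Jai2} A.~Jaikin-Zapirain, \emph{The base change in the Atiyah and the L\"uck approximation conjectures}, Geom. Funct. Anal. \textbf{29} (2019), 464--538.
\bibitem{Jai} A.~Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid}, {\tt arXiv:2403.09515}.
\bibitem{KM1} J.~Kahn, V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.
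\bibitem{KM2} J.~Kahn, V.~Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. \textbf{182} (2015), 1--72.
\bibitem{KW} J.~Kahn, A.~Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. \textbf{170} (2021), 503--573.
\bibitem{Lin} P.~Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. \textbf{5} (1993), 561--576.
\bibitem{Mor} J.~Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, in ``The Smith conjecture'', Academic Press, 1984, 37--125.
\bibitem{Sco} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978), 555--565.
\bibitem{Sun} H.~Sun, \emph{Virtual homological torsion of closed hyperbolic 3-manifolds}, J. Differential Geom. \textbf{100} (2015), 547--583.
\bibitem{Tak} M.~Takahasi, \emph{Note on chain conditions in free groups}, Osaka Math. J. \textbf{3} (1951), 221--225.
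\bibitem{Thu} W.~Thurston, \emph{The geometry and topology of 3-manifolds}, Princeton lecture notes, 1979.
\bibitem{Wei} R.~Weidmann, \emph{The Nielsen method for groups acting on trees}, Proc. London Math. Soc. \textbf{85} (2002), 93--118.
\bibitem{Wis} D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.
\end{thebibliography}

\end{document}
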